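\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\mc}{\mathcal}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\TT}{\mathfrak T}
\newcommand{\GG}{\mathfrak G}

\title[Two weight $L^p$ estimates in the nonhomogeneous setting]{Two weight $L^p$ estimates for singular integrals in the nonhomogeneous setting}
\author{Claude}
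\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a two weight $T1$ theorem from $L^p(\sigma)$ to $L^q(\omega)$, $1<p,q<\infty$, for every singular integral with a smooth Calder\'on--Zygmund kernel and every pair of Radon measures on $\R^n$. No doubling, energy or geometric condition is imposed, and common atoms are allowed. For the Cauchy and Riesz transforms the norm is comparable to the quadratic testing constants of Hyt\"onen and Vuorinen. This identifies the weights for which these operators are bounded on $L^p(w\,d\mu)$ when $\mu$ is arbitrary. The theorem persists when matrix Muckenhoupt weights with a reverse H\"older property are placed on top of the two measures. The main tool is a testing theorem for paraproducts whose tails lie in a finite dimensional space, proved by induction on the dimension of that space.
\end{abstract}

\maketitle

\section{Introduction and main results}

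Let $\mu$ be a Radon measure on $\R^n$, not necessarily doubling. This paper asks for which weights a given singular integral is bounded on $L^p(w\,d\mu)$. Benito-de la Cigo\~na, Borges, D'Emilio, Pasquariello and Wagner \cite{BBDPW} developed a matrix weighted $L^p$ theory for dyadic operators over nondoubling measures. They pointed out that for Calder\'on--Zygmund operators the existing sparse bounds do not reach the correct class of weights, even in the scalar case. Orobitg and P\'erez \cite{OP} gave a sufficient $A_p$ condition, and Tolsa \cite{Tol} described the weights that are good for all Calder\'on--Zygmund operators at once. For one operator, such as the Cauchy transform, the substitution $\sigma=w^{1-p'}\mu$, $\omega=w\mu$ leads to the two weight inequality
\begin{equation}\label{twoweight}
\Big\|\int K(\cdot,y)f(y)\,d\sigma(y)\Big\|_{L^p(\omega)}\lesssim\|f\|_{L^p(\sigma)}.
\end{equation}

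For the Hilbert transform and $p=2$, \eqref{twoweight} was characterized by testing conditions in \cite{LSSU,Lac,Hyt}, as conjectured by Nazarov, Treil and Volberg. These proofs rely on the monotonicity of the kernel through the so-called energy conditions. The higher dimensional theorems of \cite{SSU,LW,LSSUW,LSSW} either assume the energy conditions or impose geometric hypotheses on the measures that imply them. The energy conditions are not necessary for the Riesz transforms \cite{Saw}.

Much less is known when $p\ne2$. Testing on one cube at a time is then insufficient, even for doubling measures \cite{ALSU}. Vuorinen \cite{Vuo1,Vuo2} showed that dyadic models are governed by \emph{quadratic} testing conditions, and Hyt\"onen and Vuorinen conjectured the same for the Hilbert transform; see \cite{SW2}. Sawyer and Wick proved a quadratic testing theorem for the vector Riesz transforms when both measures are doubling \cite{SW1}. They also proved one for the Hilbert transform when $4/3<p<4$, assuming an energy side condition and no common atoms \cite{SW2}. The Cauchy, Beurling and Riesz transforms with general measures are listed as open in \cite{SW1}, and so are general smooth operators with doubling measures.

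Our first result covers all these cases. Let $\mc Q$ be the set of half-open axis-parallel cubes with dyadic rational vertices and side length a power of $2$. A \emph{step function} is a finite linear combination of their indicators. A \emph{smooth kernel of order $s>0$} is a smooth function $K(x,y)$, $x\neq y$, with
\begin{equation}\label{kernel}
|\nabla_x^jK(x,y)|+|\nabla_y^jK(x,y)|\le C_j|x-y|^{-s-j},\qquad j\ge0.
\end{equation}
Kernels with finitely many components are treated componentwise. We call $K$ \emph{elliptic} if $|K(x,y)|\ge c|x-y|^{-s}$ for some $c>0$.

Let $\sigma,\omega$ be Radon measures. An \emph{operator with kernel $K$} is a pair of linear maps $T,T^*$, from step functions to $L^1_{\rm loc}(\omega)$ and $L^1_{\rm loc}(\sigma)$ respectively, such that $\ang{Tf,g}_\omega=\ang{f,T^*g}_\sigma$ and
\[
Tf(x)=\int K(x,y)f(y)\,d\sigma(y),\qquad T^*g(y)=\int K(x,y)g(x)\,d\omega(x)
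\]
almost everywhere off the supports of $f$ and $g$. No boundedness is assumed a priori.

Given functions $F_Q$ indexed by cubes $Q\in\mc Q$, let $\mc R(F_Q)$ be the best constant $C$ in
\begin{equation}\label{quadratic}
\Big\|\Big(\sum_ia_i^2|F_{Q_i}|^2\Big)^{1/2}\Big\|_{L^q(\omega)}\le C\Big\|\Big(\sum_ia_i^2\1_{Q_i}\Big)^{1/2}\Big\|_{L^p(\sigma)}
\end{equation}
over all finite sequences of cubes $Q_i$ and real numbers $a_i$. The quadratic testing and Muckenhoupt constants are
\[
\TT=\mc R(\1_{3Q}T\1_Q),\quad \GG=\mc R(T\1_Q),\quad \mc A=\mc R(\tau_Q),\quad\text{where }\
\tau_Q(x)=\frac{\sigma(Q)\1_{Q^c}(x)}{(\ell(Q)+\dist(x,Q))^s}.
\]
The dual constants $\TT^*,\GG^*,\mc A^*$ are obtained by replacing $(T,\sigma,\omega,p,q)$ with $(T^*,\omega,\sigma,q',p')$.

\begin{atheorem}\label{thmA}
Let $1<p,q<\infty$, let $\sigma,\omega$ be arbitrary Radon measures on $\R^n$, and let $T$ be an operator with a smooth kernel of order $s$. Then
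\begin{equation}\label{main}
\|T\|_{L^p(\sigma)\to L^q(\omega)}\lesssim\TT+\TT^*+\mc A+\mc A^*.
\end{equation}
If the kernel is elliptic, both sides of \eqref{main} are comparable to $\GG+\GG^*$. The implicit constants depend only on $n,s,p,q$ and finitely many constants of the kernel.
\end{atheorem}

The case of main interest is $n\ge2$ and $p=q\neq2$, where neither monotonicity nor orthogonality is available. In terms of truncations the result reads as follows.

\begin{corollary}\label{cor}
Let $K$ be smooth and elliptic, for instance the Cauchy kernel, the Beurling kernel or the Riesz kernel $(x-y)/|x-y|^{s+1}$. Put $T_\varepsilon f(x)=\int_{|x-y|>\varepsilon}K(x,y)f(y)\,d\sigma(y)$. Then
\[
\sup_{\varepsilon>0}\|T_\varepsilon\|_{L^p(\sigma)\to L^q(\omega)}\sim\sup_{\varepsilon>0}\big(\GG(T_\varepsilon)+\GG^*(T_\varepsilon)\big).
\]
In particular, let $\mu$ be any Radon measure and $w,w^{1-p'}\in L^1_{\rm loc}(\mu)$. The truncated singular integrals with respect to $\mu$ are uniformly bounded on $L^p(w\,d\mu)$ if and only if the right side is finite for $\sigma=w^{1-p'}\mu$, $\omega=w\mu$ and $q=p$.
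\end{corollary}

For the Hilbert transform and $p=q$, this is the first conjecture of Hyt\"onen and Vuorinen as recorded in \cite{SW2}.

We prove Theorem \ref{thmA} together with a matrix weighted extension. Write $|\cdot|_2$ for the Euclidean norm on $\R^d$ and for the operator norm on $d\times d$ matrices. For a positive definite matrix weight $U$, the space $L^t(U,\nu)$ has norm $\||U^{1/t}f|_2\|_{L^t(\nu)}$.

\begin{definition}\label{admissible}
Let $1<t<\infty$. The weight $U$ is \emph{$t$-admissible for $\nu$} if $U$ and $U^{-t'/t}$ are locally integrable and the following hold uniformly over axis-parallel cubes $Q$.
\begin{enumerate}[(i)]
\item The matrix $A_t$ condition:
\[
\frac1{\nu(Q)}\int_Q\Big(\frac1{\nu(Q)}\int_Q|U^{1/t}(x)U^{-1/t}(y)|_2^{t'}\,d\nu(y)\Big)^{t/t'}d\nu(x)\le C.
\]
\item For some $\delta_0>0$, all the scalar weights $w=|U^{1/t}e|_2^t$ and $w=|U^{-1/t}e|_2^{t'}$, $e\in\R^d$, satisfy
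$\int_Ew\,d\nu\le C(\nu(E)/\nu(Q))^{\delta_0}\int_Qw\,d\nu$ for $E\subset Q$.
\end{enumerate}
\end{definition}

The identity matrix is admissible for every measure. Under (i), the weights in (ii) are uniformly scalar Muckenhoupt weights \cite{Gol}. Hence, by \cite{OP}, (ii) follows from (i) whenever $\nu$ does not charge hyperplanes orthogonal to the axes.

\begin{atheorem}\label{thmB}
Let $\sigma,\omega$ be arbitrary Radon measures, let $V$ be $p$-admissible for $\sigma$, and let $W$ be $q$-admissible for $\omega$. Replace \eqref{quadratic} by
\[
\Big\|\Big(\sum_i|W^{1/q}a_i|_2^2\,|F_{Q_i}|^2\Big)^{1/2}\Big\|_{L^q(\omega)}\le C\Big\|\Big(\sum_i|V^{1/p}a_i|_2^2\,\1_{Q_i}\Big)^{1/2}\Big\|_{L^p(\sigma)},\qquad a_i\in\R^d,
\]
and use $(W^{-q'/q},V^{-p'/p})$ in place of $(V,W)$ for the dual constants. Then Theorem \ref{thmA} holds for $T:L^p(V,\sigma)\to L^q(W,\omega)$. The implicit constants now depend also on $d$ and on the admissibility constants.
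\end{atheorem}

We do not track the dependence on the admissibility constants, and we do not treat matrix weights outside this class.

The proof reduces $T$ to a paraproduct $\sum_G\ang f^\sigma_G\,c_G$ whose symbols $c_G$ have tails reaching all smaller scales. These tails are what the energy conditions usually control. Because the kernel is smooth, we can arrange that the tails are polynomials of bounded degree. Our third result shows that finite dimensionality can then replace the energy conditions. The notation is explained in Section \ref{sec:rank}.

\begin{atheorem}\label{thmC}
In the setting of Theorem \ref{thmB}, every paraproduct $\Pi$ of finite rank, in the sense of Definition \ref{def:rank}, satisfies
\[
\|S\Pi f\|_{L^q(W,\omega)}\lesssim\big(\mc R(Sh_G)+\mc R(\Theta(G)\1_G)\big)\|f\|_{L^p(V,\sigma)}.
\]
\end{atheorem}

The idea is a dichotomy. Once $\omega$ has detected the oscillation of a polynomial, the martingale differences of that polynomial decay geometrically at smaller scales. Until then, the polynomial can be factored out with a summable error, which lowers the dimension.

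Several ingredients are borrowed. Good cubes are due to Nazarov, Treil and Volberg \cite{NTV}, and we insert them in a telescoping expansion as Grau de la Herr\'an and Hyt\"onen do in \cite{GH}. Taylor expansions of high order appear in the two weight theory in \cite{RSW}. Hyt\"onen, Li and Sawyer \cite{HLS} suggested that restricting to doubling cubes might circumvent the failure of the energy conditions. Matrix weights are handled by convex body stopping times \cite{NPTV}, in the language of seminorm functions \cite{BCU}, together with the nonhomogeneous sparse estimate of \cite{BBDPW}.

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects martingale inequalities, and Section \ref{sec:rank} proves Theorem \ref{thmC}. In Section \ref{sec:reduction} we reduce $T$ to a paraproduct. In Section \ref{sec:structure} we show that this paraproduct has finite rank up to a bounded error. Section \ref{sec:necessity} treats necessity and truncations.

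\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and gauges}
We write $X=L^p(V,\sigma)$ and $Y=L^q(W,\omega)$. Their duals are $X'=L^{p'}(V^{-p'/p},\sigma)$ and $Y'=L^{q'}(W^{-q'/q},\omega)$. The dual weights are again admissible, by the duality of the matrix $A_t$ condition \cite[Section 2]{BBDPW}.

For a dyadic cube $Q$, we denote by $\widehat Q$ its parent, by $Q^{(k)}$ its $k$-th ancestor and by $\ch(Q)$ its children. For $P\subseteq Q$ let $[Q:P]=\log_2(\ell(Q)/\ell(P))$. Distances between sets are taken in the supremum norm. The average $\ang f_Q^\nu$ is $0$ if $\nu(Q)=0$, and we abbreviate $f_Q=\ang f^\sigma_Q$. The martingale differences are
\[
\Delta^\nu_Qf=\sum_{P\in\ch(Q)}(\ang f^\nu_P-\ang f^\nu_Q)\1_P.
\]
Pointwise statements hold almost everywhere.

A \emph{gauge} is a function $\varphi(x,e)$ that is measurable in $x\in\R^n$ and is a seminorm in $e\in\R^d$. For $a\in\R^d$ we let $|a|$ denote the seminorm $e\mapsto|a\cdot e|$, so that a vector function $f$ gives a gauge $|f|$. \emph{Sums, maxima, averages and inequalities of gauges are understood for each fixed $e$.} We put
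\[
\ell^2_i(\varphi_i)=\Big(\sum_i\varphi_i^2\Big)^{1/2},\quad \ell^2_i(f_i)=\ell^2_i(|f_i|),\quad
\|\varphi\|_{L^t(U,\nu)}=\Big\|\sup_{|e|_2=1}\varphi(x,U^{1/t}(x)e)\Big\|_{L^t(\nu)}.
\]
This norm is monotone, and the norm of $\ell^2_i(f_i)$ is comparable to $\|(\sum_i|U^{1/t}f_i|_2^2)^{1/2}\|_{L^t(\nu)}$. Theorem \ref{thmA} is the case $d=1$, $V=W=1$, in which a gauge is simply a nonnegative function.

By Auerbach's lemma, every seminorm $a$ has an \emph{adapted basis} $e_1,\dots,e_d$, meaning that $|t_k|a(e_k)\le a(\sum_jt_je_j)$ for all $k$ and all scalars $t_j$. A seminorm $b$ with $b(e_k)\le Ca(e_k)$ for all $k$ then satisfies $b\le dCa$. Moreover $a\sim\ell^2_k(u_k)$ for $d$ vectors $u_k$. Thus the coefficients $a_i$ in the quadratic conditions may be taken to be seminorms.

We use two more elementary facts. First, the cubes containing a point form a chain, so Young's inequality gives, for $0<\theta<1$ and gauges $z_L$,
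\begin{equation}\label{young}
\ell^2_P\Big(\1_P\sum_{L\supseteq P}\theta^{[L:P]}z_L\Big)\le\frac1{1-\theta}\,\ell^2_L(z_L\1_L).
\end{equation}
Second, the dyadic descendants of $Q$ of a given generation partition $Q$. Hence
\begin{equation}\label{descend}
|F_Q|\lesssim\sum_{k\ge0}2^{-ks}\,\ell^2_{P\subseteq Q,\,[Q:P]=k}(F'_P)\ \text{ for all }Q\quad\Longrightarrow\quad\mc R(F_Q)\lesssim\mc R(F'_Q).
\end{equation}

\subsection{Martingale inequalities}
In the next lemma, cubes are dyadic subcubes of a fixed cube $R$ with side length bounded below, and $M=M^\nu$ is the maximal operator over these cubes. The constants do not depend on this truncation. In the scalar unweighted case the lemma is standard.

\begin{lemma}\label{tools}
Let $U$ be $t$-admissible for $\nu$ and $\|\cdot\|=\|\cdot\|_{L^t(U,\nu)}$. There is $\delta>0$ such that the following hold for finite families of gauges $\varphi_i$, vector functions $f_i$ and seminorms $a_i$, and for $0<\eta\le1$.
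\begin{enumerate}[\rm(a)]
\item $\|\ell^2_i(M\varphi_i)\|\lesssim\|\ell^2_i(\varphi_i)\|$.
\item If, for each $i$, the collections of cubes $(\mc C_{ij})_j$ are pairwise disjoint, then
\[
\Big\|\ell^2_{i,j}\Big(\sum_{I\in\mc C_{ij}}\Delta_If_i\Big)\Big\|\lesssim\|\ell^2_i(f_i)\|.
\]
\item Let each $\mc G_i$ be a family of cubes with a largest element. There are subfamilies $\mc F_i\subseteq\mc G_i$, containing that element, such that
\[
\ang{\varphi_i}_G\lesssim\ang{\varphi_i}_{F(G)}\quad(G\in\mc G_i),\qquad\|\ell^2_{i,\,F\in\mc F_i}(\ang{\varphi_i}_F\1_F)\|\lesssim\|\ell^2_i(\varphi_i)\|.
\]
Here $F(G)$ is the smallest cube of $\mc F_i$ containing $G$.
\item If $0\le\psi_i\le\1_{Q_i}$ and $\ang{\psi_i}_{Q_i}\le\eta$, then $\|\ell^2_i(a_i\psi_i)\|\lesssim\eta^\delta\|\ell^2_i(a_i\1_{Q_i})\|$.
\item If $I_i\subseteq Q_i$ and $\eta_i=\nu(I_i)/\nu(Q_i)\le\eta$, then $\|\ell^2_i(\eta_ia_i\1_{Q_i})\|\lesssim\eta^\delta\|\ell^2_i(a_i\1_{I_i})\|$.
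\end{enumerate}
\end{lemma}

\begin{proof}
Null cubes are ignored. Call $\mc F$ sparse if there are disjoint sets $E_F\subseteq F$, $F\in\mc F$, with $\nu(E_F)\ge\nu(F)/2$. By \cite[Theorem B]{BBDPW}, for any Radon measure $\nu$, any matrix $A_t$ weight $U$ and any sparse $\mc F$,
\[
\sum_{F\in\mc F}\frac1{\nu(F)}\int_F\int_F|U^{-1/t}(y)f(y)\cdot U^{1/t}(x)g(x)|\,d\nu(y)\,d\nu(x)\lesssim\|f\|_{L^t(\nu)}\|g\|_{L^{t'}(\nu)}.
\]
Given a gauge $\Psi$, let $\psi(y)=\sup_{|e|_2=1}\Psi(y,U^{1/t}(y)e)$. Then $\Psi(y,U^{1/t}(x)e)\le\psi(y)|U^{-1/t}(y)U^{1/t}(x)e|_2$. Taking $f$ and $g$ to be scalar multiples of coordinate vectors, we obtain
\begin{equation}\label{sparse}
\Big\|\sum_{F\in\mc F}\ang\Psi_F\1_F\Big\|\lesssim\|\Psi\|.
\end{equation}

(a), (b). In the two cases respectively, let $\Psi=\ell^2_i(\varphi_i)$ or $\Psi=\ell^2_i(f_i)$, and for $P\subseteq F$ let
\[
\Phi_{F,P}=\ell^2_i\Big(\max_{P\subseteq I\subseteq F}\ang{\varphi_i}_I\Big)\qquad\text{or}\qquad
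\Phi_{F,P}=\ell^2_{i,j}\Big(\sum_{I\in\mc C_{ij},\ P\subsetneq I\subseteq F}\Delta_If_i\big|_P\Big).
\]
For $P\subseteq F'\subsetneq F$ these seminorms satisfy
\begin{equation}\label{recursion}
\Phi_{F,P}\le\Phi_{F,\widehat{F'}}+\ang\Psi_{\widehat{F'}}+\ang\Psi_{F'}+\Phi_{F',P}.
\end{equation}
For fixed $e$ and $\alpha>0$, the union of the cubes $P$ with $\Phi_{F,P}>\alpha$ has measure $\lesssim\alpha^{-1}\int_F\Psi\,d\nu$. In case (b), this is the weak type $(1,1)$ maximal inequality for differentially subordinate Hilbert space valued martingales \cite{Bur}. In case (a), let $M'$ be the maximal operator over the cubes $P\subseteq F$ with $\Phi_{F,P}\le\alpha$, and put $\Phi'=\ell^2_i(M'\varphi_i)\le\alpha$. Doob's inequality $\int(M'\varphi_i)^2\le2\int\varphi_iM'\varphi_i$ gives $\int(\Phi')^2\le2\alpha\int_F\Psi$. Since $\Phi'+M(\Psi\1_F)>\alpha$ on the union in question, the claim follows.

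Starting from $R$, let the stopping children of $F$ be the maximal $P\subsetneq F$ such that $(\Phi_{F,P}+\ang\Psi_P)(e_k)>C\ang\Psi_F(e_k)$ for some $k$, where $(e_k)$ is adapted to $\ang\Psi_F$. For large $C$ the resulting family $\mc F$ is sparse. Iterating \eqref{recursion} gives $\Phi_{R,P}\lesssim\sum_{F\in\mc F,\,F\supseteq P}\ang\Psi_F$, and \eqref{sparse} applies.

(c). Let the stopping children of $F$ be the maximal $G\subsetneq F$ in $\mc G_i$ with $\ang{\varphi_i}_G(e_k)>2d\ang{\varphi_i}_F(e_k)$ for some $k$, where $(e_k)$ is adapted to $\ang{\varphi_i}_F$. Each $\mc F_i$ is sparse, and the first assertion holds. We have $\1_F\le2M\1_{E_F}$ and $\ell^2_F(\ang{\varphi_i}_F\1_{E_F})\le M\varphi_i$, so two applications of (a) give the second.

(d). Apply (c) to $\Psi=\ell^2_i(a_i\1_{Q_i})$ and the family of all cubes. Put $\alpha_F=\ang\Psi_F$ and $\Phi_F=\ell^2_{i:F(Q_i)=F}(a_i\psi_i)$. Since $\ell^2_{i:Q_i\supseteq Q}(a_i)\le\ang\Psi_Q$ for every $Q$, we have $\ell^2_{i:F(Q_i)=F}(a_i\1_{Q_i})\lesssim\alpha_F\1_F$. Thus $\Phi_F\lesssim\alpha_F\1_F$ and $\int\Phi_F^2\lesssim\eta\,\alpha_F^2\nu(F)$. Chebyshev's inequality on a basis adapted to $\alpha_F$ gives sets $H_F\subseteq F$ with
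\[
\Phi_F\lesssim\eta^{1/4}\alpha_F\1_F+\alpha_F\1_{H_F},\qquad\nu(H_F)\lesssim\eta^{1/2}\nu(F).
\]
The first term is handled by (c). For the second, Definition \ref{admissible}(ii) and (a) give
\[
\big\|\max_F\alpha_F\1_{H_F}\big\|^t\lesssim\eta^{\delta_0/2}\sum_F\|\alpha_F\1_F\|^t\lesssim\eta^{\delta_0/2}\sum_F\|\alpha_F\1_{E_F}\|^t\le\eta^{\delta_0/2}\|M\Psi\|^t.
\]
An $\ell^2$ norm is at most the geometric mean of the $\ell^1$ and $\ell^\infty$ norms, so \eqref{sparse} finishes the proof.

(e). We may take the $a_i$ to be vectors. For vector functions $g_i$,
\[
\sum_i\int_{Q_i}\eta_i\,a_i\cdot g_i\,d\nu=\int\sum_i(a_i\1_{I_i})\cdot(\ang{g_i}_{Q_i}\1_{I_i})\,d\nu.
\]
Now use H\"older's inequality, followed by (d) and (a) in the dual space.
\end{proof}

From now on $\delta$ is an exponent that works for all of $X,Y,X',Y'$.

\section{Paraproducts of finite rank}\label{sec:rank}

Let $\mc T$ be the finite tree of dyadic subcubes of a cube $R$ down to some generation. An \emph{array} is a family $y=(y(P))_{P\in\mc T}$ of functions in $L^\infty(\omega)$, with $y(P)$ vanishing off $P$. It \emph{lives below} $G$ if $y(P)=0$ unless $P\subseteq G$. Its square function is $Sy=\ell^2_P(y(P))$. Fix $0<\theta<1$, $B\ge1$ and a function $\Theta:\mc T\to[0,\infty)$.

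\begin{definition}\label{def:rank}
Let $\mc G\subseteq\mc T$ have a largest cube $G_0$. The $\mc G$-children of $G$ are the maximal cubes of $\mc G$ strictly inside $G$. For $G\in\mc G$ let $c_G$ be a scalar array living below $G$, and set
\[
\Pi f=\sum_{G\in\mc G}f_G\,c_G,\qquad h_G=\sum_{G'\in\mc G,\ G'\subseteq G}c_{G'}.
\]
We call $\Pi$ a \emph{paraproduct of rank $m$} if there are an $m$-dimensional vector space $\mc E$ and, for all $P\subseteq G_0$ in $\mc T$, norms $\|\cdot\|_P$ on $\mc E$ and linear maps $D_P:\mc E\to L^\infty(\omega)$ with the following properties.
\begin{enumerate}
\item[(R1)] $|D_Pv|\le B\|v\|_P\1_P$, and $B^{-1}\|v\|_{\widehat P}\le\|v\|_P\le\theta\|v\|_{\widehat P}$ for $P\neq G_0$.
\item[(R2)] For each $\mc G$-child $G'$ of $G\in\mc G$ there is $\pi_{G'}\in\mc E$ with
\[
c_G(P)=D_P\pi_{G'}\quad\text{for all }P\subseteq G',\qquad\|\pi_{G'}\|_{G'}\le B\theta^{[G:G']}\Theta(G).
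\]
\end{enumerate}
\end{definition}

The induction requires the following version of Theorem \ref{thmC} for families.

\begin{theorem}\label{rank}
Let $(\Pi^\iota)$ be a finite family of paraproducts of rank $m$ with the same $\theta,B,\Theta$. Suppose that $\mc R(\Theta(G)\1_G)\le\Lambda$ and
\begin{equation}\label{jointtest}
\|\ell^2_i(a_i\,Sh^{\iota_i}_{G_i})\|_Y\le\Lambda\|\ell^2_i(a_i\1_{G_i})\|_X
\end{equation}
for all finite sequences of indices $\iota_i$, cubes $G_i\in\mc G^{\iota_i}$ and vectors $a_i$. Then
\[
\|\ell^2_\iota(S\Pi^\iota f^\iota)\|_Y\le C\Lambda\|\ell^2_\iota(f^\iota)\|_X,
\]
where $C$ depends only on $m,\theta,B,d$ and the constants in Lemma \ref{tools}.
\end{theorem}

\begin{proof}
We suppress $\iota$. All constructions are made for each $\iota$ separately, and every norm below includes an $\ell^2$ sum over $\iota$. If $\sigma(G)=0$, then \eqref{jointtest} forces $h_{G'}=0$ for all $G'\subseteq G$, so $c_G=0$. We discard such cubes and argue by induction on $m$.

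Let $m=0$, and let $G$ be the smallest cube of $\mc G$ containing $P$. By (R2), $\Pi f(P)=f_Gh_F(P)$ for every $F\supseteq G$ in $\mc G$. Lemma \ref{tools}(c), applied to $|f|$, gives $S\Pi f\lesssim\ell^2_{F\in\mc F}(\ang{|f|}^\sigma_FSh_F)$, and \eqref{jointtest} concludes this case. Now let $m\ge1$.

\medskip\noindent\emph{Step 1: anchors.}
For $v\in\mc E$ and $P\subseteq Z$ put
\[
S_Zv=\ell^2_{L\subseteq Z}(D_Lv),\qquad\beta_{Z,P}(v)=\max_{P\subseteq L\subseteq Z}\ang{S_Lv}^\omega_L.
\]
Each $\beta_{Z,P}$ is a seminorm on $\mc E$. By (R1), $\beta_{Z,P}(v)\le B'\|v\|_Z$ with $B'=B/(1-\theta)$.

We select cubes of $\mc G$, called \emph{anchors}, independently of $f$. The anchor of generation $0$ is $G_0$. Let $A$ be an anchor whose generation is congruent to $j$ modulo $m$, where $0\le j<m$, and let $Z$ be the anchor $j$ generations above $A$. We attach to $A$ a $j$-dimensional subspace $H_A\subset\mc E$ such that
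\begin{equation}\label{seen}
\|v\|_A\le C_j\,\beta_{Z,A}(v),\qquad v\in H_A.
\end{equation}
For $j=0$ we take $H_A=\{0\}$ and $C_0=1$.

By minimizing over a coset, choose $u_A\notin H_A$ with $\beta_{Z,A}(u_A)\le\beta_{Z,A}(u_A+h)$ for all $h\in H_A$. Call a cube $P\subseteq A$ of $\mc T$ \emph{$A$-alive} if
\[
\|u_A\|_P>\beta_{A,P}(u_A).
\]
Every cube between an $A$-alive cube and $A$ is $A$-alive. The anchor children of $A$ are the maximal cubes of $\mc G$ strictly inside $A$ that are not $A$-alive.

Let $A'$ be such a child, and let $v=u_A+h$ with $h\in H_A$. Then $\beta_{Z,A}(h)\le2\beta_{Z,A}(v)$, so $\|h\|_A\le2C_j\beta_{Z,A}(v)$. Therefore
\[
\|v\|_{A'}\le\beta_{A,A'}(u_A)+\|h\|_A\le\beta_{A,A'}(v)+(B'+1)\|h\|_A\le C_{j+1}\beta_{Z,A'}(v),
\]
with $C_{j+1}=1+2(B'+1)C_j$. By homogeneity and \eqref{seen}, this bound holds on all of $H_A+\R u_A$. If $j+1<m$, we take this space as $H_{A'}$. If $j+1=m$, the bound holds on all of $\mc E$, and the cycle restarts at $A'$.

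Any $2m$ consecutive generations contain a complete cycle. Also $\beta_{Z,P}(v)\le M^\omega(S_Av)$ on $P$ whenever $P\subseteq Z\subseteq A$. Hence, if the anchor $A''$ lies $2m$ generations below $A$, then
\begin{equation}\label{decay}
|D_Pv|\lesssim\theta^{[A'':P]}\,\1_P\,M^\omega(S_Av)\qquad\text{for all }v\in\mc E,\ P\subseteq A''.
\end{equation}

\medskip\noindent\emph{Step 2: localization.}
Let $A(P)$ be the smallest anchor containing $P$, and let $A^-$ be the anchor parent of $A$. The family $\mc C(A)=\{G\in\mc G:A(G)=A\}$ consists of $A$ and the $A$-alive cubes of $\mc G$. Define
\[
f^A=\sum_{I:A(I)=A}\Delta^\sigma_If,\qquad df_A=f_A-f_{A^-},\qquad\Pi_Af=\sum_{G\in\mc C(A)}(f_G-f_A)c_G,
\]
with the convention $f_{G_0^-}=f_{G_0}$. Note that $\ang{f^A}^\sigma_G=f_G-f_A$ for $G\in\mc C(A)$, and that $f^A=df_{A'}$ on each anchor child $A'$ of $A$. We claim that
\begin{equation}\label{localization}
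\|S\Pi f\|_Y\lesssim\Lambda\|f\|_X+\|\ell^2_A(S\Pi_Af)\|_Y.
\end{equation}

The gauge $\varphi=M^\sigma|f|+\ell^2_A(f^A)$ has norm $\lesssim\|f\|_X$ by Lemma \ref{tools}(a),(b). Apply Lemma \ref{tools}(c) to $\varphi$ and the family of anchors. This gives a subfamily $\mc F$, and we put $\alpha_F=\ang\varphi^\sigma_F$. On an anchor $A$ we have $\varphi\ge\max_{A'\supseteq A}|f_{A'}|+\ell^2_{A'\supseteq A}(df_{A'})$. Therefore
\begin{equation}\label{principal}
|f_A|+|f_{A^-}|\lesssim\alpha_{F(A)},\qquad\ell^2_{A:F(A)=F}(df_A\1_A)\lesssim\alpha_F.
\end{equation}
Set
\[
\Gamma=\ell^2_F(\alpha_FSh_F)+\ell^2_A(df_A\,Sh_A)+\ell^2_A(S\Pi_Af).
\]
By \eqref{jointtest}, $\|\Gamma\|_Y$ is bounded by a multiple of the right side of \eqref{localization}.

For $G\supsetneq A$ in $\mc G$, let $G_A$ be the $\mc G$-child of $G$ containing $A$. Define elements of $\R^d\otimes\mc E$ by
\[
w_A=\sum_{G\supsetneq A}f_G\,\pi_{G_A}-f_A\sum_{A\subsetneq G\subseteq F(A)}\pi_{G_A},\qquad v_A=w_A-w_{A^-},\qquad v_{G_0}=w_{G_0}=0.
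\]
After pairing with a fixed $e\in\R^d$ these are elements of $\mc E$, so \eqref{decay} applies to them, and $S_Av_A$ is a gauge. By (R2), for $P\subseteq A$,
\begin{equation}\label{wA}
D_Pw_A=\sum_{G\supsetneq A}f_Gc_G(P)+f_Ah_A(P)-f_Ah_{F(A)}(P).
\end{equation}
Let $A'$ be an anchor child of $A$, let $F=F(A)$ and let $P\subseteq A'$. Subtracting \eqref{wA} for $A$ from \eqref{wA} for $A'$ gives
\[
D_Pv_{A'}=\Pi_Af(P)+
\begin{cases}
df_{A'}\,(h_{A'}-h_F)(P),&A'\notin\mc F,\\
f_A\,(h_F-h_{A'})(P),&A'\in\mc F.
\end{cases}
\]
The anchor children of $A$ are pairwise disjoint, and so are the $\mc F$-children of $F$. Thus \eqref{principal} yields
\begin{equation}\label{vA}
\ell^2_A(S_Av_A)\lesssim\Gamma.
\end{equation}

On the other hand, \eqref{wA} with $A=A(P)$ gives
\[
\Pi f(P)=f_{A(P)}h_{F(A(P))}(P)+\Pi_{A(P)}f(P)+\sum_{A\supseteq P}D_Pv_A.
\]
The first two terms have square functions $\lesssim\Gamma$. Split the last sum according to the number $k$ of anchor generations from $A$ down to $A(P)$. For fixed $k$ and $P$ there is at most one such $A$. The square function of the $k$-th part is at most $\ell^2_A(S_Av_A)$. For $k\ge2m$ it is also $\lesssim\theta^k\ell^2_A(M^\omega S_Av_A)$, by \eqref{decay}, because then $[A'':P]\ge k-2m$. Summing in $k$ and using Lemma \ref{tools}(a) and \eqref{vA}, we obtain \eqref{localization}.

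\medskip\noindent\emph{Step 3: lowering the rank.}
If $\mc C(A)=\{A\}$, then $\Pi_Af=0$. We consider only the other anchors, for which all cubes of $\mc C(A)$ are $A$-alive. For $P\subseteq A$ choose a linear functional $\xi_P$ on $\mc E$ with $\xi_P(u_A)=1$ and $|\xi_P(v)|\le\|v\|_P/\|u_A\|_P$. The map
\[
D'_Pv=D_Pv-\xi_P(v)D_Pu_A
\]
annihilates $u_A$, and $|D'_Pv|\le2B\|v\|_P\1_P$. So $\mc E/\R u_A$, with the quotient norms and the maps $D'_P$, satisfies (R1) with constant $2B$.

For $G\in\mc C(A)$, define $\zeta_G(P)=\xi_P(\pi_{G'})D_Pu_A$ if $P$ lies in a $\mc G$-child $G'\in\mc C(A)$ of $G$, and $\zeta_G(P)=0$ otherwise. The arrays $c_G-\zeta_G$, $G\in\mc C(A)$, define a paraproduct $\Pi'_A$ of rank $m-1$, and
\begin{equation}\label{split}
\Pi_Af=\Pi'_Af^A+\sum_{G\in\mc C(A)}(f_G-f_A)\zeta_G.
\end{equation}

We now estimate $\zeta_G$. For $j=[G:P]$, (R1) and (R2) give
\[
|\zeta_G(P)|\le B\theta^j\Theta(G)\frac{|D_Pu_A|}{\|u_A\|_P}\le B^2\theta^j\Theta(G)\min\Big(1,B^j\frac{S_Gu_A}{\|u_A\|_G}\Big)\1_P.
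\]
Choose $0<\gamma_0\le1$ with $B^{\gamma_0}\theta<1$. Then
\[
S\zeta_G\lesssim\Theta(G)\psi_G,\qquad\psi_G=\min\big(1,S_Gu_A/\|u_A\|_G\big)^{\gamma_0}\le\1_G.
\]
Define the \emph{height} of $G$ as the largest value of $[G:P]$ over $A$-alive cubes $P\subseteq G$. If it equals $k$ and is attained at $P$, then $\ang{S_Gu_A}^\omega_G<\|u_A\|_P\le\theta^k\|u_A\|_G$. By Jensen's inequality, $\ang{\psi_G}^\omega_G\le\theta^{\gamma_0k}$. Moreover, the cubes of $\mc C(A)$ of a given height are pairwise disjoint.

Take any finite sequence of anchors $A_i$ and any vectors $\phi^i_G$. We split by height, and then use Lemma \ref{tools}(d) and the hypothesis on $\Theta$. This gives
\begin{equation}\label{error}
\Big\|\ell^2_i\Big(S\sum_{G\in\mc C(A_i)}\phi^i_G\zeta_G\Big)\Big\|_Y
\lesssim\Lambda\sum_{k\ge0}\theta^{\delta\gamma_0k}\,\Big\|\ell^2_i\Big(\max_{G\in\mc C(A_i)}|\phi^i_G|\1_G\Big)\Big\|_X,
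\end{equation}
and the series converges. Since $|f_G-f_A|\1_G\le M^\sigma|f^A|$, the last term of \eqref{split} contributes $\lesssim\Lambda\|f\|_X$ to $\|\ell^2_A(S\Pi_Af)\|_Y$.

It remains to check \eqref{jointtest} for the family $(\Pi'_A)$, indexed by the pairs $(\iota,A)$. Its testing arrays are
\[
h'_G=h_G-\sum_{A'\subsetneq G}h_{A'}-\sum_{G'\in\mc C(A),\ G'\subseteq G}\zeta_{G'},\qquad G\in\mc C(A),
\]
where $A'$ runs over anchor children of $A$. The first two terms are controlled by \eqref{jointtest}, because the cubes $A'$ are disjoint subsets of $G$. The third is controlled by \eqref{error}, with $\phi^i_{G'}=a_i$ for $G'\subseteq G_i$ and $\phi^i_{G'}=0$ otherwise. The induction hypothesis now gives
\[
\|\ell^2_A(S\Pi'_Af^A)\|_Y\lesssim\Lambda\|\ell^2_A(f^A)\|_X\lesssim\Lambda\|f\|_X.
\]
Together with \eqref{localization} and \eqref{split}, this completes the proof.
\end{proof}

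\section{Reduction of singular integrals to paraproducts}\label{sec:reduction}

We begin the proof of \eqref{main} in the setting of Theorem \ref{thmB}. Since $|T\1_Q|\lesssim\tau_Q$ off $3Q$, we have $\GG\lesssim\TT+\mc A$, and similarly for $\GG^*$. Step functions are dense in $X$ and $Y'$. It is therefore enough to prove, for vector step functions $f,g$, that
\begin{equation}\label{goal}
|\ang{Tf,g}_\omega|\lesssim(\GG+\GG^*+\mc A+\mc A^*)\|f\|_X\|g\|_{Y'}.
\end{equation}
Fix $\lambda\ge1$ with $\delta\lambda>s$, and an integer $N\ge\lambda+2$. Put
\[
\gamma=\frac1{2(N+s)},\qquad\theta=2^{-1/2}.
\]
We use \eqref{kernel} only for $j\le N$.

\subsection{Random grids}
Suppose $f$ and $g$ are constant on the standard dyadic cubes of side $\ell_0$. Let $\varpi_0,\varpi_1,\dots$ be independent and uniform in $\{0,1\}^n$. The cubes of generation $j\ge0$ are
\[
\ell_0\Big(2^j(z+[0,1)^n)+\sum_{i<j}2^i\varpi_i\Big),\qquad z\in\mathbb Z^n.
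\]
Write $j(Q)$ for the generation of $Q$. Let $E_j$ be the conditional expectation onto generation $j$, with respect to $\sigma$ for $f$ and with respect to $\omega$ for $g$. A cube $J$ is \emph{good} if
\begin{equation}\label{good}
\dist\big(J,(J^{(k)})^c\big)\ge2^{-\gamma k}\ell(J^{(k)})\qquad\text{for all }k\ge r.
\end{equation}
The probability of being good is the same for all labels $(j,z)$, and it is at least $1-\sum_{k\ge r}2n(2^{-\gamma k}+2^{-k})$. We fix $r$ so that this is at least $1/2$.

Choose $j_1$ so that $2^{j_1}\ell_0$ exceeds the diameter of the union of the supports of $f$ and $g$. Telescoping gives
\[
\ang{Tf,g}_\omega=\ang{TE_{j_1}f,E_{j_1}g}_\omega+\sum_{1\le j(J)\le j_1}\Big(\ang{TE_{j(J)-1}f,\Delta^\omega_Jg}_\omega+\ang{\Delta^\sigma_Jf,T^*E_{j(J)}g}_\sigma\Big).
\]
The function $E_{j_1}f$ involves at most $2^n$ cubes, so the first term is $\lesssim\GG\|f\|_X\|g\|_{Y'}$. For the cube with label $(j,z)$, the summand depends only on the $\varpi_i$ with $i<j$, while goodness depends only on those with $i\ge j$. After taking expectations we may therefore restrict the sum to good $J$, at the cost of a factor at most $2$. By symmetry, \eqref{goal} follows if, for almost every grid and for $\epsilon\in\{0,1\}$,
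\begin{equation}\label{half}
\Big|\sum_{J\text{ good},\ 1\le j(J)\le j_1}\ang{TE_{j(J)-\epsilon}f,\Delta^\omega_Jg}_\omega\Big|\lesssim(\GG+\mc A)\|f\|_X\|g\|_{Y'}.
\end{equation}

\subsection{Extracting the paraproduct}
Almost surely some cube $R$ of the grid, with $j(R)\ge j_1+r$, contains both supports. Let $\mc T$ consist of the cubes $P\subseteq R$ with $j(P)\ge r+1$, and put
\[
D_P=\sum_{J\text{ good},\ J^{(r)}=P,\ j(J)\le j_1}\Delta^\omega_J.
\]
These are self-adjoint projections, and $\|\ell^2_P(D_Pg)\|_{Y'}\lesssim\|g\|_{Y'}$ by Lemma \ref{tools}(b). So \eqref{half} reduces to
\begin{equation}\label{sqgoal}
\|\ell^2_P(D_PTE_{j(P)-r-\epsilon}f)\|_Y\lesssim(\GG+\mc A)\|f\|_X.
\end{equation}

For $P\subsetneq I$ let $I_P$ be the child of $I$ containing $P$, and let $I_P=\emptyset$ for $P=I$. Suppose $P\subsetneq I$, and let $J$ be good with $J^{(r)}=P$. By \eqref{kernel} and \eqref{good}, for $y\notin I_P$ the oscillation of $K(\cdot,y)$ on $J$ is $\lesssim2^{-[I:P](1-\gamma(s+1))}\ell(I)^{-s}$. Thus, for every step function $\phi$,
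\begin{equation}\label{osc}
|D_PT(\phi\1_{I\setminus I_P})|\lesssim\theta^{[I:P]}\,\1_P\,\ell(I)^{-s}\int_{I\setminus I_P}|\phi|\,d\sigma.
\end{equation}

Put $\phi_{I,k}=\1_I(E_{j(I)-k-r-\epsilon}f-f_I)$ if $j(I)-k\ge r+1$, and $\phi_{I,k}=0$ otherwise. Then
\[
E_{j(P)-r-\epsilon}f=\sum_{P\subseteq I\subseteq R}\big(f_I+\phi_{I,[I:P]}\big)\1_{I\setminus I_P},\qquad\ell^2_I(\phi_{I,k})\le(k+r+1)\,\ell^2_Q(\Delta^\sigma_Qf).
\]
Each $\phi_{P,0}$ is a sum of boundedly many terms $a\1_Q$ with disjoint $Q$. Hence Lemma \ref{tools}(b) gives
\[
\|\ell^2_P(D_PT\phi_{P,0})\|_Y\lesssim\|\ell^2_P(T\phi_{P,0})\|_Y\lesssim\GG\|f\|_X.
\]
For $k\ge1$, \eqref{osc} shows that the terms $\phi_{I,k}$ with $I=P^{(k)}$ contribute to \eqref{sqgoal} at most a multiple of
\[
\theta^k\big\|\ell^2_Q\big(\ang{|\phi_{\widehat Q,k}|}^\sigma_Q\,\tau_Q\big)\big\|_Y\lesssim\theta^k\mc A\,\|\ell^2_I(M^\sigma|\phi_{I,k}|)\|_X\lesssim k\theta^k\mc A\|f\|_X.
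\]
This is summable in $k$. What remains is the array $\sum_If_Ib_I$, where
\[
b_I(P)=D_PT\1_{I\setminus I_P}\quad\text{for }P\subseteq I,\qquad b_I(P)=0\quad\text{otherwise}.
\]
For $P\subseteq Q$ we have $\sum_{I\subseteq Q}b_I(P)=D_PT\1_Q$. By Lemma \ref{tools}(b),
\begin{equation}\label{btest}
\mc R\Big(S\sum_{I\subseteq Q}b_I\Big)\lesssim\GG.
\end{equation}
We have reduced \eqref{main} to the following statement.

\begin{proposition}\label{para}
$\|S\sum_{I\in\mc T}f_Ib_I\|_Y\lesssim(\GG+\mc A)\|f\|_X$.
\end{proposition}

\section{The finite rank structure}\label{sec:structure}

Write $b_I=b_I^\bullet+b_I^\circ$, where $b^\bullet_I$ keeps only the entry $P=I$.

\subsection{Taylor expansion of the tails}
Let $\mc E$ be the space of polynomials of degree less than $N$, modulo constants. The maps $D_P$ of Section \ref{sec:reduction} act on $\mc E$.

\begin{lemma}\label{taylor}
There are norms on $\mc E$ satisfying {\rm(R1)} with $B\lesssim1$ and having the following property. For $L\subsetneq I$ in $\mc T$ there are $\pi_{I,L}\in\mc E$ and arrays $b_{I,L}$, living below $L$, such that
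\[
b^\circ_I=\sum_{L\subsetneq I}b_{I,L},\qquad b_{I,L}(P)=D_P\pi_{I,L}\quad\text{for }P\subsetneq L,
\]
and, for all $P\subseteq L$,
\begin{equation}\label{taylorbound}
\|\pi_{I,L}\|_L+\theta^{-[L:P]}|b_{I,L}(P)|\lesssim2^{-(\lambda+1)[I:L]}\,\sigma(I)\ell(I)^{-s}.
\end{equation}
\end{lemma}

\begin{proof}
The norms will discount cubes that are close to the boundary of an ancestor. For $L\subseteq Q$ put
\[
\rho(L,Q)=\frac{\ell(L)+\dist(L,Q^c)}{\ell(Q)},\qquad\kappa(L)=\min_{L\subseteq Q\subseteq R}2^{[Q:L]/2}\rho(L,Q)^{N+s}\le1,
\]
and define
\[
\|v\|_L=\kappa(L)\,\ell(L)\sup_L|\nabla v|.
\]
For $L\subsetneq Q$ we have $\frac12\rho(\widehat L,Q)\le\rho(L,Q)\le\rho(\widehat L,Q)$. Hence $2^{-N-s}\kappa(\widehat L)\le\kappa(L)\le2^{1/2}\kappa(\widehat L)$. Together with the equivalence of norms on polynomials of bounded degree, this gives the two-sided bound in (R1). If $D_P\ne0$, there is a good $J$ with $J^{(r)}=P$. Then $\rho(P,Q)\ge\rho(J,Q)\ge2^{-\gamma([Q:P]+r)}$ for all $Q\supseteq P$, so $\kappa(P)\ge2^{-r/2}$. This proves $|D_Pv|\lesssim\|v\|_P\1_P$.

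Let $I'$ be a child of $I$, and let $u(x)=\int_{I\setminus I'}K(x,y)\,d\sigma(y)$ in the interior of $I'$. There
\[
|\nabla^ju(x)|\lesssim\sigma(I)\dist(x,(I')^c)^{-s-j},\qquad j\le N.
\]
For $L\subseteq I'$, let $t_L$ be the Taylor polynomial of $u$ of degree $N-1$ at the center $x_L$ of $L$. Set $\pi_{I,I'}=t_{I'}$, and $\pi_{I,L}=t_L-t_{\widehat L}$ for $L\subsetneq I'$. Define
\[
b_{I,L}(P)=D_P\pi_{I,L}\quad(P\subsetneq L),\qquad b_{I,L}(L)=D_L(\pi_{I,L}+u-t_L).
\]
For $P\subseteq I'$, the sum of $b_{I,L}(P)$ over $L$ telescopes to $D_Pu=b_I(P)$.

Let $k=[I':L]$ and $\rho=\rho(L,I')$. If $k\ge1$, the segment from $x_L$ to $x_{\widehat L}$ stays at distance $\gtrsim\rho\,\ell(I)$ from $(I')^c$. By Taylor's theorem, for $j<N$,
\[
|\nabla^j\pi_{I,L}(x_L)|=|\nabla^j(u-t_{\widehat L})(x_L)|\lesssim\ell(L)^{N-j}\sigma(I)(\rho\,\ell(I))^{-s-N}.
\]
Since $\kappa(L)\le2^{k/2}\rho^{N+s}$, we get $\|\pi_{I,L}\|_L\lesssim2^{-k(N-1/2)}\sigma(I)\ell(I)^{-s}$. For $k=0$ this bound is immediate.

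Finally, let $J$ be good with $J^{(r)}=L$. The convex hull of $J$ and $x_L$ is at distance $\gtrsim2^{-\gamma k}\ell(I)$ from $(I')^c$. Therefore $|u-t_L|\lesssim2^{-k(N-1/2)}\sigma(I)\ell(I)^{-s}$ on $J$. As $N-\frac12\ge\lambda+1$, these bounds and (R1) give \eqref{taylorbound}.
\end{proof}

\subsection{Atoms and nondoubling cubes}
Call $I\in\mc T$ \emph{atomic} if $\sigma(\{z_I\})>\sigma(I)/2$ for some point $z_I\in I$. Put
\[
\Theta(I)=\begin{cases}0,&I\text{ atomic},\\ \sigma(I)\ell(I)^{-s},&\text{otherwise}.\end{cases}
\]
If $I$ is not atomic and $x\in I$, then $\sigma(I)\le2\sigma(I\setminus\{x\})$. The set $I\setminus\{x\}$ is the disjoint union of the dyadic cubes $Q\subsetneq I$, of arbitrarily small size, with $x\in\widehat Q\setminus Q$. There are fewer than $2^n$ of these in each generation, and each satisfies $\sigma(Q)\ell(I)^{-s}\lesssim2^{-s[I:Q]}\tau_Q(x)$. By \eqref{descend},
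\begin{equation}\label{Theta}
\mc R(\Theta(I)\1_I)\lesssim\mc A.
\end{equation}

Our doubling cubes are
\[
\mc G=\{G\in\mc T:\ \Theta(I)\le2^{\lambda[I:G]}\Theta(G)\ \text{ for all }I\in\mc T,\ I\supseteq G\}.
\]
Note that $R\in\mc G$. Let $L^*$ be the smallest cube of $\mc G$ containing $L$. A cube maximizing $\Theta(I)\ell(I)^{-\lambda}$ over $I\supseteq L$ belongs to $\mc G$, so it contains $L^*$. Hence $L^*$ is a maximizer too:
\begin{equation}\label{record}
\Theta(I)\le\big(\ell(I)/\ell(L^*)\big)^\lambda\,\Theta(L^*)\qquad\text{for all }I\supseteq L.
\end{equation}
We discard the tails of atomic cubes and move every other piece $b_{I,L}$ from $I$ to $L^*$. That is, we define
\[
\widetilde b_Q=b^\bullet_Q+\sum_{L:\,L^*=Q}\ \sum_{\substack{I\supsetneq L\\ I\text{ not atomic}}}b_{I,L},\qquad Q\in\mc T.
\]
The double sum is empty if $Q\notin\mc G$.

\begin{lemma}\label{move}
Let $\phi^i_I\in\R^d$, for $I\in\mc T$ and finitely many $i$. Write $|\phi_I|=\ell^2_i(\phi^i_I)$, and similarly for differences. Put
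\[
\phi^*=\max_I|\phi_I|\1_I,\qquad\phi^\#=\ell^2_{I\ne R}(|\phi_I-\phi_{\widehat I}|\1_I).
\]
Then
\[
\Big\|\ell^2_i\Big(S\sum_I\phi^i_I(b_I-\widetilde b_I)\Big)\Big\|_Y\lesssim\mc A\,(\|\phi^*\|_X+\|\phi^\#\|_X).
\]
\end{lemma}

\begin{proof}
Suppressing $i$, we have
\begin{equation}\label{difference}
\sum_I\phi_I(b_I-\widetilde b_I)=\sum_{I\text{ atomic}}\phi_Ib^\circ_I+\sum_{I\text{ not atomic}}\ \sum_{L\subsetneq I}(\phi_I-\phi_{L^*})\,b_{I,L}.
\end{equation}

By \eqref{osc} and \eqref{young}, the square function of the first sum is at most a multiple of
\[
\ell^2_{I\text{ atomic},\ Q\in\ch(I)}\big(|\phi_I|\,\sigma(Q)\ell(Q)^{-s}\1_{I\setminus Q}\big).
\]
We group the cubes $I$ by the point $z=z_I$. Each group is a chain. Let $I_z$ be its largest cube and let $a_z$ be the maximum of $|\phi_I|$ over the group, so that $a_z\le\phi^*(z)$.

Within a group, the terms with $z\in Q$ have disjoint supports. Each is $\lesssim a_z\tau_{Q_z}$, where $Q_z$ is the smallest such $Q$, because $\sigma(Q)\le2\sigma(Q_z)$. The terms with $z\notin Q$ are $\lesssim a_z\tau_Q$, and these cubes $Q$ are disjoint subsets of $I_z$. So the norm of the first sum is at most a multiple of
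\[
\mc A\|\ell^2_z(a_z\1_{I_z})\|_X\le2\mc A\big\|\ell^2_z\big(M^\sigma(a_z\1_{\{z\}})\big)\big\|_X\lesssim\mc A\|\phi^*\|_X.
\]

By \eqref{taylorbound} and \eqref{young}, the square function of the second sum in \eqref{difference} is $\lesssim\ell^2_L(\chi_L\1_L)$, where
\[
\chi_L=\sum_{I\supsetneq L}2^{-(\lambda+1)[I:L]}\Theta(I)|\phi_I-\phi_{L^*}|.
\]
Define
\[
y_G=\Theta(G)\sum_{j\ge1,\ G^{(j)}\subseteq R}2^{-j}|\phi_{G^{(j)}}-\phi_G|\quad(G\in\mc G),\qquad y_I=\Theta(I)|\phi_I-\phi_{I^*}|\quad(I\notin\mc G).
\]
For $I\supsetneq L^*$ we use \eqref{record}, and for $L\subsetneq I\subsetneq L^*$ we use $I^*=L^*$. This gives $\chi_L\le\sum_{I\supseteq L}2^{-[I:L]}y_I$. By \eqref{young} it suffices to estimate $\ell^2_I(y_I\1_I)$. Note that
\begin{equation}\label{jsteps}
\ell^2_I(|\phi_I-\phi_{I^{(j)}}|\1_I)\le j\,\phi^\#.
\end{equation}
By \eqref{Theta} and \eqref{jsteps}, the cubes of $\mc G$ contribute $\lesssim\mc A\sum_jj2^{-j}\|\phi^\#\|_X$.

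Now fix $j\ge1$, and consider the cubes $I$ with $[I^*:I]=j$ and $\Theta(I)\neq0$. By \eqref{record}, $\Theta(I^*)\ne0$, so neither $I$ nor $I^*$ is atomic, and
\[
\eta_I:=\sigma(I)/\sigma(I^*)\le2^{-\lambda j},\qquad\Theta(I)=2^{sj}\eta_I\Theta(I^*).
\]
By \eqref{Theta}, Lemma \ref{tools}(e) and \eqref{jsteps}, these cubes contribute at most
\begin{align*}
2^{sj}\big\|\ell^2_I\big(\eta_I|\phi_I-\phi_{I^*}|\Theta(I^*)\1_{I^*}\big)\big\|_Y
&\lesssim2^{sj}\mc A\,\big\|\ell^2_I\big(\eta_I|\phi_I-\phi_{I^*}|\1_{I^*}\big)\big\|_X\\
&\lesssim j\,2^{(s-\delta\lambda)j}\mc A\,\|\phi^\#\|_X.
\end{align*}
This is summable in $j$ because $\delta\lambda>s$.
\end{proof}

\subsection{Proof of Proposition \ref{para}}
By Lemma \ref{move} with $\phi_I=f_I$, and Lemma \ref{tools}(a),(b), it suffices to estimate $\sum_If_I\widetilde b_I$. Apply Lemma \ref{move} again, with $\phi^i_I=a_i$ for $I\subseteq Q_i$ and $\phi^i_I=0$ otherwise. Both $\phi^*$ and $\phi^\#$ are then at most $\ell^2_i(a_i\1_{Q_i})$. With \eqref{btest} this gives
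\begin{equation}\label{ctest}
\mc R(S\widetilde h_Q)\lesssim\GG+\mc A,\qquad\text{where }\ \widetilde h_Q=\sum_{I\subseteq Q}\widetilde b_I.
\end{equation}
For $G\in\mc G$ let $c_G=\sum_{I:I^*=G}\widetilde b_I$. Then
\begin{equation}\label{final}
\sum_If_I\widetilde b_I=\sum_{G\in\mc G}f_Gc_G+\sum_{I\notin\mc G}(f_I-f_{I^*})b^\bullet_I.
\end{equation}

We check that the first sum is a paraproduct of rank $\dim\mc E$. Let $G'$ be a $\mc G$-child of $G$, and let $P\subseteq G'$. The cubes $L\supseteq P$ with $L^*=G$ are exactly those with $G'\subsetneq L\subseteq G$. Hence
\[
c_G(P)=D_P\pi_{G'},\qquad\pi_{G'}=\sum_{G'\subsetneq L\subseteq G}\ \sum_{\substack{I\supsetneq L\\ I\text{ not atomic}}}\pi_{I,L}.
\]
By \eqref{taylorbound} and \eqref{record}, the inner sum has $\|\cdot\|_L$ norm $\lesssim2^{-\lambda[G:L]}\Theta(G)$. Since $2^{-\lambda}\le\frac12<\theta$,
\[
\|\pi_{G'}\|_{G'}\lesssim\Theta(G)\sum_{G'\subsetneq L\subseteq G}\theta^{[L:G']}2^{-\lambda[G:L]}\lesssim\theta^{[G:G']}\Theta(G).
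\]
This is (R2). The testing arrays are $h_G=\widetilde h_G$. So Theorem \ref{rank}, with \eqref{Theta} and \eqref{ctest}, bounds the first sum in \eqref{final}.

For the second sum, let $Q$ range over the cubes of $\mc T\setminus\mc G$ with $\widehat Q\in\mc G$. The families $\mc G^Q=\{I\subseteq Q:I^*=\widehat Q\}$ partition $\mc T\setminus\mc G$. The arrays $b^\bullet_I$, $I\in\mc G^Q$, define a paraproduct $\Pi^Q$ of rank $0$. Its testing array at $I$ is the restriction of $\widetilde h_I$ to the entries $P\in\mc G^Q$, so \eqref{jointtest} follows from \eqref{ctest}. The square function of the second sum equals
\[
\ell^2_Q(S\Pi^Qf^Q),\qquad f^Q=\1_Q\sum_{I:I^*=\widehat Q}\Delta^\sigma_If.
\]
By Lemma \ref{tools}(b), $\|\ell^2_Q(f^Q)\|_X\lesssim\|f\|_X$, and Theorem \ref{rank} applies once more. This proves Proposition \ref{para}, and with it \eqref{main} in the settings of Theorems \ref{thmA} and \ref{thmB}. \qed

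\section{Necessity and truncations}\label{sec:necessity}

\begin{proof}[End of the proof of Theorems \ref{thmA} and \ref{thmB}]
Apply $T$ to $\sum_i\pm a_i\1_{Q_i}$ and average over the signs. The Khintchine--Kahane inequalities give $\TT\le\GG\lesssim\|T\|$, and the same holds for the dual constants. By symmetry, it remains to show that $\mc A\lesssim\GG$ for elliptic kernels.

By \eqref{kernel} and ellipticity there is $C_0\ge1$ such that $|K(x,y)-K(x,y')|\le\frac12|K(x,y')|$ whenever $y,y'\in Q$ and $\dist(x,Q)\ge C_0\ell(Q)$. For such $x$ put $k_Q(x)=|\int_QK(x,y)\,d\sigma(y)|$, so that $k_Q(x)\gtrsim\tau_Q(x)$. For other $x$ put $k_Q(x)=0$.

Let $x\notin Q$ with $\dist(x,Q)<C_0\ell(Q)$. Then $Q$ is the disjoint union of the maximal dyadic $P\subset Q$ with $\dist(x,P)\ge C_0\ell(P)$. These cubes satisfy $\dist(x,P)\sim\ell(P)$, so there are boundedly many in each generation. For each of them, $\sigma(P)\ell(Q)^{-s}\lesssim2^{-s[Q:P]}k_P(x)$. By \eqref{descend},
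\begin{equation}\label{necessity}
\mc A\lesssim\mc R(k_Q).
\end{equation}
Since $k_Q\le|T\1_Q|$, this finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Necessity follows by averaging over signs, as above. Conversely, let $\Lambda=\sup_\varepsilon(\GG(T_\varepsilon)+\GG^*(T_\varepsilon))$. We have $k_Q\le|T_\varepsilon\1_Q|$ for $\varepsilon<\ell(Q)$. So \eqref{necessity} and its dual give $\mc A+\mc A^*\lesssim\Lambda$.

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The kernels $\chi(|x-y|/\varepsilon)K(x,y)$ satisfy \eqref{kernel} uniformly in $\varepsilon$. Let $\widetilde T_\varepsilon$ be the corresponding integral operators. Let $Q$ run over one generation of dyadic cubes, of diameter less than $\varepsilon$ and comparable to $\varepsilon$. Then
\[
|T_\varepsilon f(x)-\widetilde T_\varepsilon f(x)|\lesssim\varepsilon^{-s}\int_{\varepsilon<|x-y|<2\varepsilon}|f|\,d\sigma\lesssim\ell^2_Q\big(\ang{|f|}^\sigma_Q\,\tau_Q(x)\big).
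\]
Hence $\|T_\varepsilon-\widetilde T_\varepsilon\|\lesssim\mc A$, and the testing constants of $\widetilde T_\varepsilon$ are $\lesssim\Lambda$. Theorem \ref{thmA} gives $\|\widetilde T_\varepsilon\|\lesssim\Lambda$, and therefore $\|T_\varepsilon\|\lesssim\Lambda$. The last assertion follows from the substitution $f\mapsto fw^{1-p'}$, which is an isometry of $L^p(\sigma)$ onto $L^p(w\,d\mu)$.
\end{proof}

\end{document}
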